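\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathsf E}
\newcommand{\Prob}{\mathsf P}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}

\begin{document}

\title{Anderson localization for Gaussian potentials\\ with singular spectral measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Spectral and dynamical localization at strong disorder and at all energies is proved for every stationary Gaussian potential on $\Z^d$ whose spectral measure is not carried by a set of Hausdorff dimension at most $d-1$. No decay of correlations is assumed, and the bound $d-1$ is sharp. Localization is also proved for all non-constant isotropic Gaussian fields sampled on $\Z^d$, $d\ge2$, including the monochromatic random wave.
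\end{abstract}

\section*{Introduction}

A quantum particle in a disordered crystal is commonly described, after Anderson \cite{An}, by the operator
\[
H_\lambda=\Delta+U+\lambda V\quad\text{on }\ell^2(\Z^d).
\]
Here $\Delta$ is the adjacency operator of the lattice, $U$ is a fixed background potential, $V$ is a stationary random field, and $\lambda$ is the strength of the disorder. If the values of $V$ are independent and have a bounded density, then for large $\lambda$ the spectrum is pure point and the eigenfunctions decay exponentially. This can be shown by multiscale analysis \cite{FS,DK1} or by fractional moments \cite{AM}.

The simplest correlated potentials are Gaussian. Such a potential is specified by its spectral measure $\sigma$, and it is natural to ask for which $\sigma$ strong disorder still localizes. The question is most delicate when $\sigma$ occupies only a small set of frequencies. In the physics literature, missing frequencies have been proposed as a mechanism for delocalization at weak disorder \cite{IK}.

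Two features of independent potentials are at stake. The first is that one value of the potential can be varied while the others are frozen. The results of von Dreifus and Klein \cite{DK2} and of Aizenman and Molchanov \cite{AM} on correlated potentials keep this feature as a hypothesis. For a Gaussian field it means that $V(0)$ has positive conditional variance given all the other values. By Kolmogorov's interpolation formula, $\sigma$ must then have an absolutely continuous part whose density has an integrable reciprocal.

The second feature is that distant regions decouple. Kr\"uger \cite{Kr} and Leonhardt, Peyerimhoff, Tautenhahn and Veseli\'c \cite{LPTV} dispense with conditional regularity for potentials built from independent variables with exponentially decaying influence. Tautenhahn \cite{Ta} proves a Wegner estimate for Gaussian potentials with exponentially decaying covariance. Related results for Gaussian potentials in the continuum are in \cite{FLM}, and for specially constructed non-Gaussian deterministic ensembles in \cite{Ch}.

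If $\sigma$ is singular, the first feature is always lost, since each value of $V$ is a function of the others. The second may be lost too, since the covariance need not tend to zero. The results above do not apply to such fields.

We prove localization for large $\lambda$, at all energies and for every background $U$, in two cases.
\begin{itemize}
\item \emph{The measure $\sigma$ is not carried by a set of Hausdorff dimension at most $d-1$} (Theorem~\ref{thm:dim}). Nothing else is assumed. The threshold is sharp: there is a spectral measure of dimension $d-1$ for which the spectrum is absolutely continuous at every $\lambda$.
\item \emph{$V$ is the restriction to $\Z^d$ of an arbitrary non-constant isotropic Gaussian field on $\R^d$, $d\ge 2$} (Theorem~\ref{thm:iso}). This includes the monochromatic random wave, whose spectral measure has dimension exactly $d-1$.
\end{itemize}

Independence is replaced by a weak form of local nondeterminism, a notion introduced by Berman \cite{Be} and Pitt \cite{Pi} for the study of local times. We need it only for averages of $V$ with nonnegative weights, and with an exponentially small constant. It gives a product bound for the joint density of eigenvalues of any number of weakly correlated cubes. Strong disorder then pays for the exponential loss. The dimension $d-1$ enters twice. Above it, trigonometric polynomials cannot be too small on the support of $\sigma$, and strongly correlated cubes are too few to form a long path.

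Section~1 fixes notation and recalls the standard tools. Section~2 introduces the nondeterminism condition and derives eigenvalue estimates from it. Section~3 contains the multiscale analysis, and Section~4 applies it to the two classes of fields. The estimates for trigonometric polynomials are proved in the appendix.

\section{Preliminaries}

We write $|x|$ for the maximum norm and $|x|_1$ for the $\ell^1$ norm. A \emph{cube} $Q$ of side $s(Q)=n$ is a translate of $\{1,\dots,n\}^d$ in $\Z^d$, and $\partial Q$ is the set of sites at distance exactly $1$ from $Q$. The \emph{box} $B(x,L)=\{y\in\Z^d:|y-x|\le L\}$ is a cube of side $2L+1$.

\subsection{Gaussian fields}

All fields are real, centered, stationary and Gaussian. The covariance and the spectral measure of $V$ are related by
\[
K(x)=\E\,V(0)V(x)=\int_{\T^d}e^{i\xi\cdot x}\,\sigma(d\xi),\qquad \T=\R/2\pi\Z .
\]
For a finitely supported $p\colon\Z^d\to\R$ put $V(p)=\sum_x p(x)V(x)$ and $\hat p(\xi)=\sum_x p(x)e^{i\xi\cdot x}$. If $\norm{\cdot}$ denotes the norm of $L^2(\Prob)$, then $\norm{V(p)}^2=\int|\hat p|^2\,d\sigma$.

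\begin{lemma}\label{lem:shift}
Let $Y_1,\dots,Y_N$ be linearly independent variables of the form $V(p)$ with $\norm{Y_i}\le2$, and let $h_i(x)=\E\,V(x)Y_i$. Then
\[
V=V'+\sum_{i=1}^N t_ih_i,
\]
where the random vector $t$ is independent of the process $V'$ and has a density bounded by $1$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the covariance matrix of $Y$ and put $t=\Gamma^{-1}Y$. Then $\sum t_ih_i(x)$ is the orthogonal projection of $V(x)$ onto the span of the $Y_i$, which gives the independence. The density of $t$ is at most $(2\pi)^{-N/2}(\det\Gamma)^{1/2}$, and $\det\Gamma\le4^N$ by Hadamard's inequality.
\end{proof}

\subsection{Lattice Schr\"odinger operators}

Let $H=\eps\Delta+v$, where $0<\eps\le1$, $v\colon\Z^d\to\R$ is arbitrary, and $(\Delta\psi)(x)=\sum_{|y-x|_1=1}\psi(y)$. Denote by $H_Q$ the compression of $H$ to $\ell^2(Q)$. By \emph{an eigenvalue of $H_Q$}, regarded as a function of $v$, we mean the $j$-th smallest one for a fixed $j$. The min-max principle gives, for each such function $\mu$,
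\begin{equation}\label{minmax}
\min_Q h\le\mu(v+h)-\mu(v)\le\max_Q h .
\end{equation}

We use the Berezanskii--Shnol theorem in the following form \cite[Section~7]{Ki}. For almost every $E$ with respect to the spectral resolution of $H$, the equation $H\psi=E\psi$ has a nonzero polynomially bounded solution. Hence, if all such solutions belong to $\ell^2$, the spectrum is pure point.

\begin{definition}
A field $V$ is \emph{localizing} if there is $\lambda_0>1$ with the following property. For every $\lambda\ge\lambda_0$ and every $U\colon\Z^d\to\R$, almost surely $H_\lambda=\Delta+U+\lambda V$ has an orthonormal basis of eigenfunctions $\psi_j$, and there are finite random constants $C_x$ such that
\begin{equation}\label{loc}
\sum_j|\psi_j(x)\psi_j(y)|\le C_x\,\lambda^{-|x-y|/15},\qquad x,y\in\Z^d .
\end{equation}
\end{definition}

Inequality \eqref{loc} implies that every $\psi_j$ decays exponentially. It also implies dynamical localization, because its left side dominates $\sup_t|\langle\delta_y,e^{-itH_\lambda}\delta_x\rangle|$.

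\section{Admissible fields and their eigenvalue estimates}

\begin{definition}
A field $V$ with $K(0)=1$ is \emph{admissible} if there are $A\ge1$ and $\gamma\in(0,1)$ for which the following two conditions hold.
\begin{itemize}
\item[(N)] (\emph{Nondeterminism of averages.}) Let $Q,Q'$ be disjoint cubes of sides at most $n$, contained in a common cube of side $D$. For all probability vectors $p$ on $Q$ and $q$ on $Q'$,
\[
\norm{V(p)-V(q)}^2\ge e^{-An}D^{-A}.
\]
\item[(S)] (\emph{Sublinear number of large correlations.}) For all $L,\ell\ge1$,
\[
\#\{x:\ |x|\le L,\ |K(x)|>1/\ell\}\le A\,\ell^AL^{1-\gamma}.
\]
\end{itemize}
\end{definition}

In this section $V$ is admissible and $H=\eps\Delta+U+V$. All bounds are uniform in $\eps$ and in the deterministic potential $U$.

We average along directions in which the eigenvalues are monotone, as in the Gaussian Wegner estimates of \cite{FLM,Ta}. The directions come from probability vectors of minimal variance. This is the usual duality of capacity theory; for its Gaussian form see \cite{AMS}.

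\subsection{Two cubes}

\begin{lemma}\label{lem:two}
Let $Q,Q',n,D$ be as in {\rm(N)}, and let $\mu,\mu'$ be eigenvalues of $H_Q,H_{Q'}$. Then for all $\eta>0$
\[
\Prob(|\mu-\mu'|\le\eta)\le2\eta\,e^{An}D^A .
\]
\end{lemma}

\begin{proof}
Let $Y$ have minimal norm in the compact convex set of all $V(p)-V(q)$, and let $h(x)=\E\,V(x)Y$. By minimality,
\[
h(x)-h(y)\ge\norm{Y}^2\ge e^{-An}D^{-A},\qquad x\in Q,\ y\in Q'.
\]
Write $V=V'+th$ as in Lemma~\ref{lem:shift} and fix $V'$. By \eqref{minmax}, $\mu-\mu'$ increases in $t$ at rate at least $e^{-An}D^{-A}$. The assertion follows.
\end{proof}

\subsection{Many cubes}

Let $p$ be a probability vector on a cube of side $n$. Apply (N) to $p$ and its translate by $ne_1$. By stationarity,
\begin{equation}\label{onecube}
\norm{V(p)}^2\ge\tfrac14e^{-An}(2n)^{-A}\ge e^{-4An}.
\end{equation}
For two cubes put $\kappa(Q,Q')=\max\{|K(x-y)|:x\in Q,\ y\in Q'\}$.

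\begin{lemma}\label{lem:many}
Let $Q_0,\dots,Q_N$ be cubes, $g_i=e^{-4As(Q_i)}$ and $\kappa_{ij}=\kappa(Q_i,Q_j)$. Assume that
\begin{equation}\label{dominance}
\sum_{1\le j\le N,\ j\ne i}\kappa_{ij}+\sum_{j=1}^N\kappa_{0j}\le\frac{g_i}2,\qquad i=1,\dots,N.
\end{equation}
If $\mu_i$ is an eigenvalue of $H_{Q_i}$, then the vector $(\mu_1-\mu_0,\dots,\mu_N-\mu_0)$ has a density bounded by $\prod_{i=1}^N(2/g_i)$.
\end{lemma}

\begin{proof}
For $i\ge1$ let $Y_i=V(p_i)$ have minimal norm among the probability vectors on $Q_i$, and let $h_i(x)=\E\,V(x)Y_i$. Minimality and \eqref{onecube} give $h_i\ge\norm{Y_i}^2\ge g_i$ on $Q_i$. Also $|h_j|\le\kappa_{ij}$ on $Q_i$ for every $i\ge0$. The covariance matrix of the $Y_i$ is strictly diagonally dominant, so Lemma~\ref{lem:shift} applies. Fix $V'$ and consider the Lipschitz map $\Phi\colon\R^N\to\R^N$ given by $\Phi_i(t)=\mu_i-\mu_0$.

This map is injective. Given $t\ne t'$, choose $i$ with $|t_i-t_i'|=|t-t'|$, say with $t_i>t'_i$. Then \eqref{minmax} and \eqref{dominance} give $\Phi_i(t)-\Phi_i(t')\ge|t-t'|\,g_i/2>0$.

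By \eqref{minmax} again, almost everywhere
\[
\partial_i\Phi_i-\sum_{j\ne i}|\partial_j\Phi_i|\ge g_i-\kappa_{0i}-\sum_{j\ne i}(\kappa_{ij}+\kappa_{0j})\ge g_i/2 .
\]
Divide row $i$ of the Jacobian matrix by $g_i/2$. By Gershgorin's theorem, all eigenvalues of the resulting matrix have modulus at least $1$. Hence $|\det D\Phi|\ge\prod(g_i/2)$. The area formula now gives $|\Phi^{-1}(S)|\le|S|\prod(2/g_i)$ for Borel sets $S$. Since $t$ has density at most $1$, the lemma follows.
\end{proof}

\section{Localization for admissible fields}

Let $M\ge2d$ be a constant, to be chosen later. A cube $Q$ is \emph{resonant} at the energy $E$ if $H_Q$ has an eigenvalue within distance $e^{-Ms(Q)}$ of $E$. Given a solution $\psi\colon\Z^d\to\mathbb C$ of $H\psi=E\psi$, we call a site $y$ \emph{$(\ell,m)$-regular} if
\[
|\psi(y)|\le e^{-m\ell}\max_{B(y,\ell)}|\psi| .
\]
The entries of $(H_Q-E)\psi|_Q$ are bounded by $2d\max_{\partial Q}|\psi|$. So a non-resonant cube $Q$ of side $s$ satisfies
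\begin{equation}\label{nonres}
\max_Q|\psi|\le2d\,s^{d/2}e^{Ms}\max_{\partial Q}|\psi|\le e^{2Ms}\max_{\partial Q}|\psi| .
\end{equation}

\subsection{A deterministic decay estimate}

Multiscale arguments with a sublinear number of bad boxes go back to Bourgain, Goldstein and Schlag \cite{BGS}. We need a version that tolerates the exponential factor in \eqref{nonres}, as well as one resonance on each scale. In this subsection the potential, $E$ and $\psi$ are fixed.

\begin{lemma}\label{lem:det}
For every $\alpha\in(0,1)$ there is an integer $b\ge4$, depending only on $\alpha$, with the following property. Let $\ell,L\ge1$ and $n\ge0$ be integers, $m>2Mb$ and $\Lambda=B(x,L)$. Assume that
\begin{itemize}
\item[\rm(i)] at most $2^{\alpha n}$ sites $y$ with $B(y,\ell)\subset\Lambda$ fail to be $(\ell,m)$-regular;
\item[\rm(ii)] $\Lambda$ contains no resonant cube of side at least $2^n\ell$;
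\item[\rm(iii)] $\Lambda$ contains no two disjoint resonant cubes with sides $\ell\le s\le s'\le3bs$.
\end{itemize}
Then $|\psi(x)|\le e^{-m(L-2^{n-1}b\ell)}\max_\Lambda|\psi|$.
\end{lemma}

\begin{proof}
Let $\theta=2^{\alpha-1}<1$. Choose an integer $T\ge1$ with $400\,\theta^T\le1-\theta$, and put $b=20\cdot4^T$. Let $R_{-1}=\ell$, and let $X_{-1}$ be the exceptional set in (i). For $i\ge0$ let $R_i=2^ib\ell$, and let $X_i$ be the set of sites $y$ with $B(y,R_i)\subset\Lambda$ that are not $(R_i,m/2)$-regular. We argue by induction on $n$. The induction hypothesis is used only in Step~1, which is empty for $n=0$.

\emph{Step 1.} We show that for $0\le i<n$ the set $X_i$ is covered by at most $2\cdot2^{\alpha(n-i)}$ boxes of radius $2R_i$.

Let $y\in X_i$. The conclusion of the lemma fails for $B(y,R_i)$ with $i$ in place of $n$. So this box contains either more than $2^{\alpha i}$ points of $X_{-1}$, or a resonant cube with side in $[2^i\ell,3b2^i\ell]$. Take a maximal disjoint family of boxes $B(y,R_i)$ with $y\in X_i$. By (i), at most $2^{\alpha(n-i)}$ of them are of the first kind. By (iii), at most one is of the second kind. Doubling their radii gives the cover.

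\emph{Step 2.} We construct a family of cubes, called \emph{obstacles}, whose sides sum to at most $R_n/4$ and which has the following property.
\begin{itemize}
\item[$(*)$] Each $y\in X_{-1}$ lies in an obstacle $O$ such that, if $O\subset\Lambda$ and $\psi(y)\ne0$, then $|\psi(y)|<\max_O|\psi|$.
\end{itemize}

Put $I=\max(n-T,-1)$. If $I\ge0$, take as obstacles the boxes $B(y,R_0)$ with $y\in X_{-1}$, and also, for $0\le i<I$, the boxes of Step~1 with their radii increased to $4R_i$. Their sides sum to at most
\[
3\cdot2^{\alpha n}R_0+18\sum_{0\le i<I}2^{\alpha(n-i)}R_i\le\frac{21\,\theta^T}{1-\theta}R_n .
\]

Next cover $X_I$ by cubes. Use the boxes of Step~1 if $I\ge0$, and one cube of side $2^T\ell$ for each point if $I=-1$. The sum $S$ of their sides satisfies
\[
S\le10\cdot2^{\alpha T}R_I=10\,\theta^TR_n\quad(I\ge0),\qquad S\le4^T\ell\le R_n/20\quad(I=-1).
\]
In both cases $2S\le bR_I$. Whenever two of the cubes are at distance at most $1$, replace them by a cube that contains both and whose side is the sum of their sides. This does not change $S$. When the process stops, each cube $Q$ has side at least $\max(2^n\ell,R_I)$, and $\partial Q\cap X_I=\emptyset$. Add the $(R_I+1)$-neighbourhoods of these cubes to the obstacles. Their sides sum to at most $5S$, so the total is at most $R_n/4$.

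To check $(*)$, let $i\le I$ be the largest index with $y\in X_i$. If $i<I$, some obstacle $O$ contains $B(y,R_{i+1})$. When $O\subset\Lambda$, the site $y\notin X_{i+1}$ is $(R_{i+1},m/2)$-regular, which gives $(*)$. If $i=I$, then $y$ lies in one of the final cubes $Q$; let $O$ be the corresponding obstacle. When $O\subset\Lambda$, the cube $Q$ is non-resonant by (ii), and all sites of $\partial Q$ are $(R_I,m/2)$-regular. By \eqref{nonres},
\[
|\psi(y)|\le e^{2MS-mR_I/2}\max_O|\psi|\le e^{(Mb-m/2)R_I}\max_O|\psi| ,
\]
and the last exponent is negative.

\emph{Step 3.} We may assume that $\psi(x)\ne0$. Put $f(t)=\max_{B(x,t)}|\psi|$. Call an integer $t\ge0$ \emph{blocked} if some obstacle meets both $B(x,t)$ and its complement. A cube of side $s$ blocks fewer than $s$ integers, so at most $R_n/4$ integers are blocked.

Let $t\le L-\ell$ be unblocked, and let $y$ maximize $|\psi|$ on $B(x,t)$. Every obstacle containing $y$ lies in $B(x,t)$, so $y\notin X_{-1}$ by $(*)$. Hence $f(t+\ell)\ge e^{m\ell}f(t)$.

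Start from $t=0$. As long as $t\le L-\ell$, increase $t$ by $1$ if it is blocked and by $\ell$ otherwise. The steps of the second type have total length at least $L-\ell-R_n/4\ge L-R_n/2$. Since $f$ is nondecreasing, $f(L)\ge e^{m(L-R_n/2)}f(0)$.
\end{proof}

\subsection{Probability of bad boxes}

Again let $V$ be admissible and $H=\eps\Delta+U+V$. Put $\alpha=1-\gamma/4$ and take $b$ from Lemma~\ref{lem:det}. Fix integers
\[
a\ge8(d+A)/\gamma,\qquad J=4a,\qquad \nu=4da^2+4d+4,\qquad L_0\ge\max(4b,\,4J5^de^{4A}),
\]
and put $L_k=L_0^{a^k}$. None of these numbers depends on $M$. Below, ``$M$ large'' means large in terms of these numbers and $d,A$ only.

A box of radius $L_k$ is called a \emph{$k$-box}. Two $k$-boxes $\Lambda,\Lambda'$ are \emph{unrelated} if $\kappa(\Lambda,\Lambda')\le1/L_k$, and \emph{related} otherwise. Intersecting boxes are related, since $K(0)=1$.

\begin{definition}
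A $0$-box is \emph{bad} at $E$ if it contains a resonant cube of side $1$. For $k\ge1$, a $k$-box is \emph{bad} at $E$ if it contains either a resonant cube with side in $(a^{k-1},a^k]$, or $J$ pairwise unrelated bad $(k-1)$-boxes.
\end{definition}

Only cubes whose side is logarithmic in $L_k$ enter this definition. For this reason a polynomially small correlation is enough to verify \eqref{dominance}. We unfold the definition into trees, as is done in the renormalization of dependent percolation (see e.g.\ \cite{Sz}), and apply Lemma~\ref{lem:many} to all the leaves at once.

\begin{proposition}\label{prop:bad}
For $M$ large, all $k\ge0$ and all unrelated $k$-boxes $\Lambda,\Lambda'$,
\[
\Prob(\Lambda\text{ and }\Lambda'\text{ are both bad at some }E\in\R)\le2L_k^{4d+2-\nu}.
\]
\end{proposition}

\begin{proof}
The set of energies at which both boxes are bad is obtained by finitely many unions and intersections from the intervals $[\mu-e^{-Ms(Q)},\mu+e^{-Ms(Q)}]$. Here $Q$ is a cube in one of the boxes and $\mu$ is an eigenvalue of $H_Q$. If this set is nonempty, its minimum is the left endpoint of such an interval. Each box contributes at most $(3L_k)^{2d+1}\le L_k^{4d+2}$ intervals. By symmetry, it is enough to fix a cube $Q_0\subset\Lambda'$ and an eigenvalue $\mu_0$ of $H_{Q_0}$, and to prove that
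\begin{equation}\label{goal}
\Prob(\Lambda\text{ is bad at }E_0)\le L_k^{-\nu},\qquad E_0=\mu_0-e^{-Ms(Q_0)}.
\end{equation}

Define \emph{witnesses}, which are deterministic families of cubes, by recursion. A witness for a $0$-box is a single cube of side $1$ in it. A witness for a $k$-box is either a single cube in it with side in $(a^{k-1},a^k]$, or a union of witnesses for $J$ pairwise unrelated $(k-1)$-boxes in it. A witness for a $k$-box has at most $J^k$ cubes. A box is bad exactly when all cubes of one of its witnesses are resonant.

Let $\{Q_1,\dots,Q_N\}$ be a witness for $\Lambda$, and suppose that $Q_i$ entered it as the single cube of a $j$-box. Then $s(Q_i)\le a^j$. Every other cube of the witness is separated from $Q_i$ at some level $l$ with $j\le l<k$, in the sense that the two lie in unrelated $l$-boxes chosen in the same $(l+1)$-box. At most $J^{l+1}$ cubes are separated at level $l$. Moreover, $Q_0$ lies in a box unrelated to $\Lambda$. Since $l+1\le a^l$, the left side of \eqref{dominance} is at most
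\[
\sum_{l\ge j}\frac{J^{l+1}}{L_l}\le\sum_{l\ge j}\Big(\frac J{L_0}\Big)^{a^l}\le2\Big(\frac J{L_0}\Big)^{a^j}\le\frac12e^{-4Aa^j}\le\frac{g_i}2 .
\]
So Lemma~\ref{lem:many} applies. Write $s_i=s(Q_i)$ and sum over the choices of eigenvalues. For $M$ large,
\[
\Prob(Q_1,\dots,Q_N\text{ are resonant at }E_0)\le\prod_{i=1}^N4s_i^de^{(4A-M)s_i}\le\prod_{i=1}^Ne^{-Ms_i/2}.
\]

Let $Z_k$ be the sum of the last product over all witnesses for a $k$-box. A $k$-box has at most $L_k^{2d}$ sites, so $Z_0\le L_0^{2d}e^{-M/2}$ and
\[
Z_k\le L_k^{2d}e^{-Ma^{k-1}/2}+\big(L_k^{2d}Z_{k-1}\big)^J,\qquad k\ge1 .
\]
We have $e^{-Ma^{k-1}/2}=L_k^{-M/(2a\log L_0)}$. Thus, for $M$ large, $Z_0\le L_0^{-\nu}$ and the first term is at most $L_k^{-2\nu}$ for all $k\ge1$. If $Z_{k-1}\le L_{k-1}^{-\nu}=L_k^{-\nu/a}$, the second term is at most $L_k^{-J\nu/(2a)}=L_k^{-2\nu}$. By induction $Z_k\le L_k^{-\nu}$, which proves \eqref{goal}.
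\end{proof}

\subsection{Decay of eigenfunctions}

Put
\[
m_0=\log\frac1{2d\eps}-M,\qquad m_{k+1}=m_k(1-b/L_k),
\]
and assume that $\eps$ is so small that $m_0>4Mb$. Since $\sum_kb/L_k\le1/2$, we have $m_k\ge m_0/2>2Mb$ for all $k$.

Let $\ell=L_k$ and $L\ge L_{k+1}$. The choice of $a$ gives
\begin{equation}\label{scales}
\ell^2\le\ell^{d+A+1}\le L^{\gamma/4}.
\end{equation}
Suppose that two $k$-boxes inside a box of radius $L$ are related. Then the difference of their centers is within $2\ell$ of a point $z$ with $|z|\le2L$ and $|K(z)|>1/\ell$. By (S), the number of these $k$-boxes that are related to a given one of them is at most
\begin{equation}\label{count}
(5\ell)^dA\ell^A(2L)^{1-\gamma}\le J^{-1}\ell^{d+A+1}L^{1-\gamma}\le J^{-1}L^{1-\gamma/2}.
\end{equation}
Note also that $2^n\ge L^\alpha$ implies $2^{\alpha n}\ge L^{1-\gamma/2}$.

\begin{proposition}\label{prop:good}
Let $H\psi=E\psi$. If a $k$-box is not bad at $E$ and contains no resonant cube of side greater than $a^k$, then its center is $(L_k,m_k)$-regular.
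\end{proposition}

\begin{proof}
For $k=0$, every site $y$ of the box satisfies $|U(y)+V(y)-E|>e^{-M}$. The equation then gives $|\psi(y)|\le e^{-m_0}\max_{B(y,1)}|\psi|$, and we iterate this $L_0$ times.

Assume the statement for $k$, and let $\Lambda$ be a $(k+1)$-box that satisfies the hypotheses. Put $\ell=L_k$ and $L=L_{k+1}$. The box $\Lambda$ contains no resonant cube of side greater than $a^k$. Since $\ell>a^k$, conditions (ii) and (iii) of Lemma~\ref{lem:det} hold for every $n$.

By the induction hypothesis, a $k$-box in $\Lambda$ whose center is not $(\ell,m_k)$-regular is bad. A maximal family of pairwise unrelated bad $k$-boxes in $\Lambda$ has fewer than $J$ members, and every bad $k$-box in $\Lambda$ is related to one of them. By \eqref{count}, there are at most $L^{1-\gamma/2}$ bad $k$-boxes in $\Lambda$. So (i) holds with $m=m_k$ and the least $n$ such that $2^n\ge L^\alpha$. For this $n$, \eqref{scales} gives $2^{n-1}b\ell\le bL^{1-\gamma/4}\ell\le bL/\ell$. Lemma~\ref{lem:det} completes the induction.
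\end{proof}

We conclude with a two-box argument in the manner of von Dreifus and Klein \cite{DK1}. The passage to dynamical bounds is also standard; compare \cite{GK}.

\begin{theorem}\label{thm:main}
Let $V$ have spectral measure $\sigma$. Suppose that $\sigma\ge c\,\sigma^*$, where $c>0$ and $\sigma^*$ is the spectral measure of an admissible field. Then $V$ is localizing.
\end{theorem}

\begin{proof}
In law, $V=\sqrt c\,V^*+V^{**}$, where the two fields are independent and have spectral measures $\sigma^*$ and $\sigma-c\sigma^*$. With $\eps=1/(\lambda\sqrt c)$ we get
\[
H:=\eps H_\lambda=\eps\Delta+(\eps U+V^{**}/\sqrt c)+V^*.
\]
Our estimates are uniform in the background. We apply them conditionally on $V^{**}$ and then integrate.

\emph{Step 1.} Let $\Omega_k(x)$ be the event that, for every $E\in\R$, the box $B(x,5L_{k+2})$ contains
\begin{itemize}
\item[(a)] no two unrelated bad $k$-boxes;
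\item[(b)] no two disjoint resonant cubes with sides $a^k<s\le s'\le6bs$.
\end{itemize}
This box has side $D\le L_k^{2a^2}$. By Proposition~\ref{prop:bad}, (a) fails with probability at most $2D^{2d}L_k^{4d+2-\nu}\le2L_k^{-2}$. If (b) fails, the two cubes have eigenvalues within $2e^{-Ms}$ of each other. By Lemma~\ref{lem:two}, for $M$ large this has probability at most
\[
\sum_{s>a^k}D^{2d}(6bs)^{2d+1}\cdot4e^{-Ms}e^{6Abs}D^A\le D^{2d+A}e^{-Ma^k/2}\le L_k^{-2}.
\]
We now fix $M$, and then take $\lambda$ so large that $m_0>4Mb$. By the Borel--Cantelli lemma, almost surely, for every $x$ the event $\Omega_k(x)$ occurs for all large $k$.

\emph{Step 2.} Suppose that $\Omega_k(x)$ occurs and that $L=\lfloor|x-y|/3\rfloor$ lies in $[L_{k+1},L_{k+2})$. We claim that for every $E$ and every solution of $H\psi=E\psi$, one of the sites $x,y$ is $(L,m_0/4)$-regular.

The boxes $B(x,L)$ and $B(y,L)$ are disjoint and lie in $B(x,5L_{k+2})$. Put $\ell=L_k$ and let $n$ be the largest integer with $2^nb\ell\le L$. By \eqref{scales}, $2^n>L/(2b\ell)\ge L/\ell^2\ge L^\alpha$. Any cube in either box has side at most $3L<6b\,2^n\ell$. By (b), one of the two boxes, call it $\Lambda$, therefore satisfies condition (ii) of Lemma~\ref{lem:det}. Condition (iii) also follows from (b).

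To check (i), consider a $k$-box in $\Lambda$ whose center is not $(\ell,m_k)$-regular. By Proposition~\ref{prop:good}, it is bad or it contains a resonant cube of some side $s\in(a^k,3\ell]$. The bad boxes are pairwise related by (a), so \eqref{count} bounds their number. For each $s$, the boxes of the second kind pairwise intersect by (b). So there are at most $3\ell(5\ell)^d\le J^{-1}\ell^{d+2}\le J^{-1}L^{1-\gamma/2}$ boxes of the second kind. The total is at most $L^{1-\gamma/2}\le2^{\alpha n}$.

Lemma~\ref{lem:det} now applies with $m=m_k$. Since $2^{n-1}b\ell\le L/2$ and $m_k\ge m_0/2$, the claim follows.

\emph{Step 3.} By Steps 1 and 2, almost surely the conclusion of Step~2 holds for every $x$ and all $y$ sufficiently far from $x$. Let $\psi$ be a polynomially bounded solution with $\psi(x)\ne0$. For large $L$ the site $x$ is not $(L,m_0/4)$-regular. Hence all distant sites $y$ are regular, and $\psi$ decays exponentially. By the Berezanskii--Shnol theorem, $H$ has an orthonormal basis of eigenfunctions $\psi_j$.

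For all sites $z,z'$ we have $\sum_j|\psi_j(z)\psi_j(z')|\le1$. Split the indices $j$ according to which of $x,y$ is regular for $\psi_j$. For all $y$ sufficiently far from $x$ this gives
\[
\sum_j|\psi_j(x)\psi_j(y)|\le2(2L+1)^de^{-m_0L/4},\qquad L=\lfloor|x-y|/3\rfloor .
\]
Since $m_0=\log\lambda-O(1)$, we obtain \eqref{loc} for large $\lambda$.
\end{proof}

\section{Spectral conditions for localization}

In this section and in the appendix, $c$ and $C$ denote positive constants that depend only on $d$ and on the measure under consideration. They may vary between occurrences.

\subsection{Spectral measures of dimension greater than $d-1$}

\begin{theorem}\label{thm:dim}
Let $V$ be a stationary Gaussian field on $\Z^d$, $d\ge1$. If its spectral measure is not carried by a Borel set of Hausdorff dimension at most $d-1$, then $V$ is localizing.
\end{theorem}

\begin{proof}
Write $\mathcal B(\xi,r)$ for open balls in $\T^d$. The set of $\xi$ at which $\sup_{r>0}r^{-s}\sigma(\mathcal B(\xi,r))=\infty$ has Hausdorff dimension at most $s$ \cite[Proposition~4.9]{Fa}. The intersection of these sets over $s=d-1+1/j$, $j\ge2$, has dimension at most $d-1$, so it does not carry $\sigma$. Hence, for some $\gamma\in(0,1)$ and $C$, the symmetric set
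\[
\{\xi:\ \sigma(\mathcal B(\xi,r))\le Cr^{d-1+\gamma}\text{ for all }r>0\}
\]
has positive measure. Let $\sigma^*$ be the normalized restriction of $\sigma$ to this set. With a new constant,
\begin{equation}\label{frostman}
\sigma^*(\mathcal B(\xi,r))\le Cr^{d-1+\gamma},\qquad\xi\in\T^d,\ r>0 .
\end{equation}
By Theorem~\ref{thm:main}, it remains to show that the field with spectral measure $\sigma^*$ is admissible. Condition (N) follows from Lemmas~\ref{lem:log} and~\ref{lem:wronski}.

For (S), let $K^*$ be the covariance of this field and put $\vartheta_L(\xi)=\sum_xe^{-x\cdot x/L^2}e^{i\xi\cdot x}$. Poisson summation gives $0\le\vartheta_L(\xi)\le CL^de^{-cL^2|\xi|^2}$ on $[-\pi,\pi]^d$. By \eqref{frostman},
\[
\sum_{|x|\le L}K^*(x)^2\le C\iint\vartheta_L(\xi-\xi')\,\sigma^*(d\xi)\,\sigma^*(d\xi')\le CL^{1-\gamma}.
\]
Chebyshev's inequality gives (S).
\end{proof}

\begin{remark}
An example is the product of the middle-thirds Cantor measure on $\T$ and the Haar measure on $\T^{d-1}$. It is purely singular, and $K(3^je_1)=K(e_1)\ne0$ for all $j$. So this localizing field is not even mixing.
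\end{remark}

\begin{remark}[Sharpness]
Let $V(x)=\zeta(x_2,\dots,x_d)$, where the variables $\zeta(\cdot)$ are independent standard Gaussians. For $d=1$ this is a random constant. The spectral measure is the Haar measure of $\{\xi_1=0\}$, which has dimension $d-1$. With $U=0$ we have $H_\lambda=\Delta_\Z\otimes1+1\otimes H'$ for a self-adjoint operator $H'$. The spectral measure of a product vector is a convolution with an absolutely continuous measure. Thus $H_\lambda$ has purely absolutely continuous spectrum for every $\lambda$.
\end{remark}

\subsection{Isotropic fields}

At the critical dimension the shape of the support matters. A sphere has a useful property: its complexification contains frequencies whose real part lies in $2\pi\Z^d$. On the lattice, the corresponding waves are \emph{positive} exponentials, so they distinguish probability vectors on disjoint cubes.

\begin{theorem}\label{thm:iso}
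Let $X$ be a centered Gaussian field on $\R^d$, $d\ge2$, whose covariance is a continuous non-constant function of the Euclidean distance. Then the restriction of $X$ to $\Z^d$ is localizing.
\end{theorem}

\begin{proof}
The spectral measure of $X$ on $\R^d$ is a mixture of the uniform probability measures $\omega_\rho$ on the spheres of radius $\rho\ge0$. Since the covariance is not constant, some interval $[\rho_1,\rho_2]\subset(0,\infty)$ has positive weight. Let $\sigma^*$ be the corresponding part of the mixture, normalized and reduced modulo $2\pi\Z^d$. By the classical decay of Bessel functions, its covariance is $O(|x|^{-(d-1)/2})$. This gives (S).

By Theorem~\ref{thm:main}, it remains to prove (N). Let $Q,Q',n,D,p,q$ be as in (N) and put $F=\hat p-\hat q$. We show that
\begin{equation}\label{sphere}
\int|F|^2\,d\omega_\rho\ge e^{-Cn}D^{-(d-2)},\qquad\rho_1\le\rho\le\rho_2 .
\end{equation}

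\emph{Step 1.} Let $\delta\ge1$ be the distance between $Q$ and $Q'$. Translations, permutations and reflections of the coordinates do not change the integral. So we may assume that $0\in Q$ and that $y_2-x_2\ge\delta$ for all $x\in Q$, $y\in Q'$. Then $|x|\le n$ on $Q$, while $|y|\le\delta+2n$ and $y_2\ge\delta$ on $Q'$. Hence
\begin{equation}\label{cone}
|x|\le x_2+2n,\qquad x\in Q\cup Q'.
\end{equation}
Let $u\perp e_1$ be a Euclidean unit vector with $|u-e_2|_1\le1/(4D)$. Then $u\cdot(y-x)\ge3/4$ for $x\in Q$, $y\in Q'$. Consider the entire function
\[
f(z)=F(\xi(z)),\qquad\xi(z)=\rho\,(e_1\cos z+u\sin z).
\]

Fix an integer $N$ with $\pi N\ge\rho_2$, and define $\tau_\rho>0$ by $\rho\cosh\tau_\rho=2\pi N$. The numbers $\tau_\rho$ lie in a fixed compact interval $[\tau',\tau'']\subset(0,\infty)$. We have $\xi(i\tau_\rho)=2\pi Ne_1+i\beta u$, where $\beta=\rho\sinh\tau_\rho\in[\pi N,2\pi N]$. Since $u\cdot x\le2n$ on $Q$,
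\begin{equation}\label{alias}
f(i\tau_\rho)=\sum_x(p(x)-q(x))e^{-\beta u\cdot x}\ge(1-e^{-3\beta/4})\,e^{-\beta\max_Qu\cdot x}\ge e^{-Cn}.
\end{equation}

\emph{Step 2.} Let $\Pi$ be the rectangle of all $z=\phi+i\tau$ with $|\phi|\le1/4$ and $0\le\tau\le\tau''+1$. There $\operatorname{Im}\xi(z)=(\rho\sinh\tau)\,w$, where $w=-e_1\sin\phi+u\cos\phi$ satisfies $|w-e_2|_1\le1$. By \eqref{cone}, $w\cdot x\ge x_2-|x|\ge-2n$ on $Q\cup Q'$. Therefore
\begin{equation}\label{upper}
|f|\le e^{Cn}\quad\text{on }\Pi,
\end{equation}
however far apart the cubes are.

Let $\chi$ be the harmonic measure of $\Pi$ at $i\tau_\rho$, restricted to the base $[-1/4,1/4]$. Its mass is at least $c$. Its density is at most $1/(\pi\tau')$, by comparison with the half-plane. Since $\log|f|$ is subharmonic, \eqref{alias} and \eqref{upper} give $\int\log|f|\,d\chi\ge-Cn$. Also $\int\log|\sin\phi|\,d\chi\ge-C$. Jensen's inequality for the normalized measure $\chi$ now yields
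\[
\int_{-1/4}^{1/4}|f(\phi)|^2|\sin\phi|^{d-2}\,d\phi\ge e^{-Cn}.
\]
In the coordinates $(\phi,u)\in[-\pi,\pi]\times S^{d-2}$, the measure $\omega_\rho$ is a constant multiple of $|\sin\phi|^{d-2}\,d\phi\,du$. The vectors $u$ allowed in Step~1 form a set of measure at least $cD^{-(d-2)}$. Integrating over them proves \eqref{sphere}.
\end{proof}

\begin{remark}[Smaller dimensions]
Theorem~\ref{thm:main} also covers every separable covariance $K(x)=\prod_iK_i(x_i)$ with $K_i(0)=1$ and $K_i(n)=O(|n|^{-\gamma})$ for some $\gamma\in(0,1)$. Condition (S) is immediate. Integrating a Fej\'er kernel shows that each one-dimensional spectral measure satisfies \eqref{frostman} with $d=1$. Estimate \eqref{logstep} for their product then follows from its one-dimensional case by changing one factor at a time. Lemma~\ref{lem:wronski} gives (N).
\end{remark}

\begin{remark}
Some fields of critical dimension are not covered. If $\sigma$ is carried by $\{\sum_i\cos\xi_i=0\}$, the average of $V$ over the neighbours of any site vanishes, so (N) fails. We make no claim about this case.
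\end{remark}

\appendix
\section{Trigonometric polynomials on fractal measures}

Inequalities of Remez type on sets of dimension greater than $d-1$ are known; see \cite{BB}. We need a bound for $\hat p-\hat q$ that is exponential in the sides of the cubes but only polynomial in their distance, so we give a direct proof. The use of logarithmic derivatives to remove the large degree is in the spirit of Nazarov's proof of the Tur\'an lemma \cite{Na}.

Below, $d\xi$ is the normalized Haar measure. For a probability measure $\sigma$ on $\T^d$, let $\sigma_j$ be obtained by spreading the mass of each dyadic cell of side $2\pi2^{-j}$ uniformly over that cell. Thus $\sigma_0=d\xi$, the density of $\sigma_j$ is at most $2^{jd}$, and $\sigma_j\to\sigma$ weakly. We shall use that
\begin{equation}\label{kernel}
\sup_{z\in\mathbb C}\int_\T|e^{it}-z|^{-\theta}\,dt<\infty,\qquad0<\theta<1 .
\end{equation}

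\begin{lemma}\label{lem:log}
Let $\sigma$ satisfy the bound \eqref{frostman}. For every nonzero trigonometric polynomial $P$ with frequencies in a cube of side $n$,
\begin{equation}\label{logstep}
\Big|\int\log|P|\,d(\sigma_{j+1}-\sigma_j)\Big|\le Cn\,2^{-j\gamma/2},\qquad j\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Put $u=\log|P|$ and $\theta=1-\gamma/2$. On almost every line parallel to a coordinate axis, $u$ is a constant plus at most $n$ terms $\log|e^{it}-z_l|$. For $r,r'>0$ we have $|\log r-\log r'|\le C|r-r'|^\theta\big(r^{-\theta}+(r')^{-\theta}\big)$. Using \eqref{kernel} and moving one coordinate at a time, we get
\[
\int|u(\xi+h)-u(\xi)|\,d\xi\le Cn|h|^\theta .
\]
Let $u_j$ be obtained by averaging $u$ over the dyadic cells of level $j$. Then $\int|u-u_j|\,d\xi\le Cn2^{-j\theta}$. By \eqref{frostman}, the density of $\sigma_{j+1}$ is at most $C2^{j(1-\gamma)}$. Hence
\[
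\Big|\int u\,d(\sigma_{j+1}-\sigma_j)\Big|=\Big|\int(u-u_j)\,d\sigma_{j+1}\Big|\le Cn\,2^{j(1-\gamma-\theta)}=Cn\,2^{-j\gamma/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:wronski}
Suppose that a probability measure $\sigma$ satisfies \eqref{logstep} for all such $P$. Then, for $p,q,n,D$ as in {\rm(N)},
\[
\int|\hat p-\hat q|^2\,d\sigma\ge e^{-Cn}D^{-C}.
\]
\end{lemma}

\begin{proof}
Translate the cubes so that $0\in Q$. Their projections on some coordinate axis are disjoint; let $\partial$ be the derivative in the corresponding variable. Put
\[
F=\hat p-\hat q,\qquad W=\hat p\,\partial\hat q-\hat q\,\partial\hat p=F\,\partial\hat p-\hat p\,\partial F .
\]
The frequencies of $W$ lie in $Q+Q'$, a cube of side at most $2n$. The number $|W(0)|$ is the distance between the barycenters of $p$ and $q$ along the chosen axis, so $|W(0)|\ge1$.

Mahler's inequality \cite{Ma} bounds the sum of the moduli of the coefficients of a polynomial $P$ with partial degrees $n_1,\dots,n_d$ by $2^{n_1+\dots+n_d}\exp\int\log|P|\,d\xi$. Thus $\int\log|W|\,d\xi\ge-Cn$. By \eqref{logstep},
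\begin{equation}\label{W}
\int\log|W|\,d\sigma_j\ge-Cn\qquad\text{for all }j .
\end{equation}

Since $|\hat p|\le1$ and $|\partial\hat p|\le D$, we have $|W|\le|F|\,G$ almost everywhere, where $G=D+|\partial F/F|$. On almost every line in the chosen direction, $F$ is a nonzero constant times $e^{irt}\prod_l(e^{it}-z_l)$, with $|r|\le D$ and at most $D$ factors. There $G\le2D+\sum_l|e^{it}-z_l|^{-1}$. By \eqref{kernel}, $\int G^{1/2}\,d\xi\le CD$.

Let $j\ge0$ be the least integer with $2^{j\gamma/2}\ge D$. By Jensen's inequality,
\[
\int\log G\,d\sigma_j\le2\log\Big(2^{jd}\int G^{1/2}\,d\xi\Big)\le C(1+\log D).
\]
Together with \eqref{W}, this gives $\int\log|F|\,d\sigma_j\ge-C(n+\log D)$.

The function $\log|F|$ is upper semicontinuous and bounded above. Apply \eqref{logstep} to $F$, whose frequencies lie in a cube of side $D$. We obtain
\[
\int\log|F|\,d\sigma\ge\limsup_{i\to\infty}\int\log|F|\,d\sigma_i\ge\int\log|F|\,d\sigma_j-CD\,2^{-j\gamma/2}\ge-C(n+\log D).
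\]
One more application of Jensen's inequality finishes the proof.
\end{proof}

\end{document}
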